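\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{assum}{Assumption}
\numberwithin{equation}{section}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\R}{\mathbf R}
\newcommand{\E}{\mathbf E}
\newcommand{\D}{\mathcal D}
\newcommand{\tM}{\widetilde M}

\title[Weyl remainder on generic negatively curved surfaces]{Polynomial lower bounds for the Weyl remainder on generic negatively curved surfaces of finite regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R_g(\lambda)$ be the remainder in Weyl's law on a closed orientable surface of negative curvature. A folklore conjecture predicts that $R_g(\lambda)=\mathcal O(\lambda^\varepsilon)$ for a generic metric $g$. We show that, in the sense of Baire category, it is false in every finite regularity: for $k\ge2$, a generic $C^k$ metric satisfies $R_g(\lambda)=\Omega_\pm(\lambda^{2/(2k+1)-\varepsilon})$. For a generic $C^\infty$ metric, the remainder exceeds any prescribed subpolynomial rate.

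The proof uses conformal perturbations which barely move the closed geodesics, but align polynomially many phases in the trace formula. We also obtain $R_g(\lambda)=\Omega_\pm((\log\lambda)^{1/2-\varepsilon})$ for every smooth metric of negative curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Fluctuations of the counting function}
Let $(M,g)$ be a closed, connected, orientable surface of negative curvature, and let $\lambda_j^2$, with $\lambda_j\ge0$, be the eigenvalues of the nonnegative Laplacian $\Delta_g$. We study the Weyl remainder
\[R_g(\lambda):=\#\{j:\lambda_j\le\lambda\}-\frac{\operatorname{Area}(M,g)}{4\pi}\lambda^2 .\]
B\'erard \cite{Ber77} proved that $R_g(\lambda)=\mathcal O(\lambda/\log\lambda)$ for smooth $g$. The remainder is expected to be far smaller. The spectrum of a chaotic system is believed to be as rigid as that of a large random matrix \cite{BGS84,Berry85}, whose counting function fluctuates only logarithmically. Jakobson, Polterovich and Toth \cite[\S1.3]{JPT08} record the folklore conjecture that a generic negatively curved surface satisfies
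\begin{equation}\label{eq:conj}
R_g(\lambda)=\mathcal O(\lambda^\varepsilon)\qquad\text{for all }\varepsilon>0 .
\end{equation}
Some metrics have to be excluded, since the remainder is $\Omega(\lambda^{1/2}/\log\lambda)$ on certain arithmetic surfaces \cite{Hej76}.

The conjecture does not specify what ``generic'' means. The customary meaning in spectral geometry, as in Uhlenbeck's theorem on simple eigenvalues \cite{Uhl76}, is that the property holds on a residual set of $C^k$ metrics. We disprove \eqref{eq:conj} in this sense for every finite $k$.

\subsection{Lower bounds from the trace formula}
In constant curvature, Hejhal \cite{Hej76} and Randol \cite{Ran78} showed that $R_g(\lambda)=\Omega((\log\lambda)^{1/2-\varepsilon})$. In variable curvature, the main theorem of \cite{JPT08} is
\begin{equation}\label{eq:JPT}
R_g(\lambda)=\Omega\big((\log\lambda)^{\Pr(-\mathfrak u/2)/h_{\rm top}-\varepsilon}\big).
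\end{equation}
Here $\mathfrak u$ is the expansion rate of the geodesic flow in the unstable direction, $\Pr$ is the topological pressure and $h_{\rm top}=\Pr(0)$. We know of no better lower bound for generic negatively curved metrics.

These results come from the trace formula, which writes a smoothed version of $R_g$ as a sum of terms $A_\gamma\e^{\ii\lambda L_\gamma}$ over closed geodesics. One chooses $\lambda$ by Dirichlet's principle so that the phases line up. Aligning $n$ phases in this way requires $\lambda$ to be exponentially large in $n$, which explains the logarithms.

We vary the metric instead. The idea is taken from Moy \cite{Moy26a}, who showed that a perturbation of size $h^\alpha$ oscillating at scale $h^\beta$, where $h=\lambda^{-1}$ and $2\beta<\alpha$, changes the phases of the trace formula and preserves its leading amplitudes, up to a small multiple of $|\log h|$. Random perturbations of this kind were introduced by Ingremeau and Vogel \cite{IV23}, and are used in \cite{Moy26b} to study spectral statistics. There the purpose is to decorrelate the phases, whereas ours is to make them agree. Perturbations which act on the lengths of individual closed geodesics also appear in the work of Dolgopyat--Jakobson \cite{DJ16} and Schenck \cite{Sch20} on gaps in the length spectrum.

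\subsection{Main results}
For $k\in\{2,3,\ldots,\infty\}$, let $\mathcal M^k$ be the space of negatively curved $C^k$ metrics on $M$, with the $C^k$ topology. It is a Baire space. We write $f=\Omega_\pm(\Upsilon)$ if $\limsup_{\lambda\to\infty}\pm f(\lambda)/\Upsilon(\lambda)>0$ for both signs.

\begin{thm}[Finite regularity]\label{thm:Ck}
Let $2\le k<\infty$. For all $g$ in a residual subset of $\mathcal M^k$, one has
\[R_g(\lambda)=\Omega_\pm(\lambda^b)\qquad\text{for every }b<\frac{2}{2k+1}.\]
In particular, the metrics satisfying \eqref{eq:conj} form a meagre subset of $\mathcal M^k$.
\end{thm}

In the smooth category, \eqref{eq:conj} cannot be strengthened to any fixed subpolynomial bound.

\begin{thm}[Smooth metrics]\label{thm:smooth}
Let $\Upsilon$ be a positive function with $\Upsilon(\lambda)=\mathcal O(\lambda^\varepsilon)$ for all $\varepsilon>0$. Then $R_g=\Omega_\pm(\Upsilon)$ for all $g$ in a residual subset of $\mathcal M^\infty$.
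\end{thm}

For instance, the remainder of a generic smooth metric is not bounded by any power of $\log\lambda$. Both theorems are consequences of the next one.

\begin{thm}[Perturbations with a large remainder]\label{thm:pert}
Let $\bar g\in\mathcal M^\infty$, $2\le k<\infty$ and $b<\frac2{2k+1}$. For every $\varepsilon>0$, there exist $\lambda>1/\varepsilon$ and $\varphi\in C^\infty(M)$ with $\|\varphi\|_{C^k}<\varepsilon$ such that $g=\e^{2\varphi}\bar g$ satisfies, for both signs,
\[\sup_{\lambda/2\le\mu\le2\lambda}\pm R_g(\mu)>\lambda^b .\]
\end{thm}

The same tools give a result which involves no perturbation.

\begin{thm}\label{thm:all}
For every $g\in\mathcal M^\infty$ and $\varepsilon>0$, one has $R_g(\lambda)=\Omega_\pm((\log\lambda)^{1/2-\varepsilon})$.
\end{thm}

\begin{rem}\leavevmode
\begin{itemize}
\item Since the pressure is convex and $\Pr(-\mathfrak u)=0$, we have $\Pr(-\mathfrak u/2)\le h_{\rm top}/2$. Equality forces $\mathfrak u$ to be cohomologous to a constant, and then the curvature is constant by a theorem of Katok \cite{Kat82}. Thus Theorem \ref{thm:all} improves \eqref{eq:JPT} for every metric of nonconstant curvature.
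\item We do not decide whether \eqref{eq:conj} holds on a residual subset of $\mathcal M^\infty$, or for almost every metric in a probabilistic sense. We also do not know whether the exponent $\frac2{2k+1}$ is optimal.
\end{itemize}
\end{rem}

The exponent arises as follows. About $X$ closed geodesics have an unstable multiplier below $X$. Each has amplitude at least $X^{-1/2}$, and those of nearly equal length are at distance at least $r\approx X^{-1/2}$ from one another in phase space. A perturbation of size $\lambda^{-1}$ in the $r$-neighborhood of one of them rotates its phase and hardly affects the others. A point of $M$ lies in at most $r^{-1}$ such neighborhoods, so a combination with random coefficients has $C^k$ norm about $\lambda^{-1}r^{-k-1/2}$. We may therefore take $r\approx\lambda^{-2/(2k+1)}$, and the aligned terms add up to $X^{1/2}\approx r^{-1}$.

Two difficulties remain. The coefficients must be chosen to align the phases, and yet cancel like random signs. Moreover, in variable curvature the selected geodesics may carry a tiny fraction of the total amplitude, so the other terms cannot be bounded in absolute value. We deal with both by drawing the coefficients from a rapidly oscillating product measure. Such a measure biases the selected phases, but slowly varying functions cannot distinguish it from a fixed centered one.

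\subsection{Organization of the paper}
In \S\ref{sec:dyn} we estimate the geodesics of the perturbed metric, and select a large family of well separated closed geodesics. In \S\ref{sec:trace} we prove the trace formula. We need it up to a prescribed multiple of $\log\lambda$, with control of the parameter dependence of the full amplitudes, so we derive it from the Hadamard parametrix and use no result of \cite{Moy26a}. The perturbations are constructed in \S\ref{sec:tubes}, and Theorem \ref{thm:pert} is proved in \S\ref{sec:align}. The other three theorems are deduced in \S\ref{sec:end}.

\subsection{Notations and conventions}
We fix $\bar g\in\mathcal M^\infty$. Unless another metric is named, norms and covariant derivatives refer to $\bar g$, and unit tangent bundles carry its Sasaki metric. The universal cover is $\tM$, with deck group $\Gamma$. We let $\ell_0$ be the length of the shortest closed $\bar g$-geodesic, and set $\delta:=\min(1,\ell_0)/8$.

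Closed geodesics are unoriented and not necessarily primitive. Those of two negatively curved metrics are identified through their free homotopy classes. We denote by $L_\gamma$, $L^\#_\gamma$ and $P_\gamma$ the length, primitive length and linearized Poincar\'e map of $\gamma$. The eigenvalues of $P_\gamma$ are $J_\gamma^{\pm1}$ with $J_\gamma>1$, so that
\[|\det(I-P_\gamma)|=J_\gamma+J_\gamma^{-1}-2\le J_\gamma .\]

The notation $A\lesssim B$ means $|A|\le CB$, and $A\prec B$ means $|A|\le C(\log\lambda)^CB$. Constants may depend on $\bar g$, on the order of the derivatives involved, and on parameters declared to be fixed. A quantity is $\mathcal O(\lambda^{-\infty})$ if it is $\mathcal O(\lambda^{-n})$ for every $n$.

\section{Classical dynamics}\label{sec:dyn}

In \S\S\ref{ss:geod}--\ref{ss:closed} and in \S\ref{sec:trace} we work in the following setting.

\begin{assum}\label{ass}
Constants $\mathfrak c>0$ and $(B_i)_{i\ge0}$ are fixed. The parameter $\lambda$ is large, and
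\[\lambda^{-2/5}\le r\le1,\qquad 2\le T\le\mathfrak c\log\lambda .\]
We consider the metrics $g_s=\e^{2\varphi_s}\bar g$ for $|s|\le1$, where $\varphi_s=\varphi+s\psi$ and $\varphi,\psi\in C^\infty(M)$ satisfy
\[\|\varphi\|_{C^i}+\|\psi\|_{C^i}\le B_ir^{2-i}\quad(i\ge0),\qquad \|\varphi\|_{C^2}+\|\psi\|_{C^2}\le\varepsilon_0 .\]
\end{assum}

Here $\varepsilon_0>0$ is small and depends only on $\bar g$. In particular $\frac12\le\e^{\varphi_s}\le2$, and the curvature $K_s=\e^{-2\varphi_s}(K_{\bar g}+\Delta_{\bar g}\varphi_s)$ lies between two fixed negative constants. Let $d$ be the $g_s$-distance on $\tM$. By volume comparison, there is $C_1=C_1(\bar g)$ such that
\begin{equation}\label{eq:count}
\#\{a\in\Gamma:d(p,aq)\le T+2\}+\#\{\gamma:L_\gamma\le T+2\}\lesssim\e^{C_1T}\qquad(p,q\in\tM).
\end{equation}

\subsection{Estimates on the perturbed geodesics}\label{ss:geod}
In Fermi coordinates $(x,y)$ about a complete $\bar g$-geodesic of $\tM$, we have $\bar g=\mathfrak j^2\dd x^2+\dd y^2$. On the strip $|y|\le1$, the function $\mathfrak j\ge1$ is bounded with all its derivatives, uniformly in the geodesic.

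\begin{lem}[Distance to an unperturbed geodesic]\label{lem:max}
Let $c$ be a unit speed $g_s$-geodesic. At any interior local maximum of $|y\circ c|$ one has $|y\circ c|\lesssim\|\dd\varphi_s\|_\infty$. Moreover, $|(y\circ c)''|\lesssim|y\circ c|+\|\dd\varphi_s\|_\infty$ everywhere.
\end{lem}

\begin{proof}
The Levi-Civita connections of $g_s$ and $\bar g$ differ by a tensor of size $\mathcal O(|\dd\varphi_s|)$. Hence
\[(y\circ c)''=\frac{\partial_y\mathfrak j}{\mathfrak j}\big(|c'|^2-((y\circ c)')^2\big)+\mathcal O(\|\dd\varphi_s\|_\infty).\]
By Sturm comparison, $\partial_y\mathfrak j/\mathfrak j$ has the sign of $y$, and its modulus is comparable to $\min(|y|,1)$. Both claims follow.
\end{proof}

\begin{defi}
A function $f(p,q,s)$ on $\{d(p,q)\le T+2\}$ is \emph{tame} if $r^i\nabla^i_{p,q}\partial_s^mf\prec1$ for all $i,m\ge0$. We use the same word for functions of fewer variables.
\end{defi}

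For example, $K_s$ is tame. Let $c(\sigma)=c(\sigma;p,q,s)$, $0\le\sigma\le1$, be the $g_s$-geodesic from $p$ to $q$. Let $\Theta(p,q)$ be the Jacobian of the $g_s$-exponential map at $p$, evaluated at $c'(0)$. To estimate derivatives at a given pair $(p,q)$, we use the Fermi chart of a $\bar g$-geodesic through these two points. By Lemma \ref{lem:max}, the curve $c$ stays in the strip $|y|\le1$. In this chart, $\D^\alpha$ denotes a product of $|\alpha|$ operators among $r\partial_p$, $r\partial_q$ and $\partial_s$.

The losses in the next proposition are polynomial in $T$, as in the symbol estimates of \cite{NZ09}.

\begin{prop}[Geodesic segments]\label{prop:seg}
On $\{d\le T+2\}$, the following holds.
\begin{enumerate}
\item For $|\alpha|\ge1$, we have $\D^\alpha c\prec r$ and $\D^\alpha c'\prec r$. Consequently, if $f$ is tame then so is $f(p,c(\sigma),s)$, uniformly in $\sigma$.
\item The function $d^2$ is tame. Where $d\ge\ell_0/2$, we have $\D^\alpha\partial_{p,q}d\prec r$ for $|\alpha|\ge1$.
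\item We have $\Theta\ge1$, and $\log\Theta$ is tame.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{1.} Write the geodesic equation as $c''+\Xi_s(c)(c',c')=0$. We have $c'\prec1$, and the Christoffel symbols satisfy
\[\Xi_s\lesssim1,\qquad\partial^i\partial_s^m\Xi_s\lesssim r^{1-i}\quad\text{if }i+m\ge1 .\]
We argue by induction on $|\alpha|$. The field $Y=\D^\alpha c$ solves
\begin{equation}\label{eq:lin}
Y''+2\Xi_s(c',Y')+(\partial\Xi_s\cdot Y)(c',c')=Z,
\end{equation}
where $Z$ is a linear combination of terms
\[(\partial^i\partial_s^m\Xi_s)(c)\,\D^{\beta_1}c\cdots\D^{\beta_i}c\;\D^{\beta}c'\,\D^{\beta'}c' .\]
All the multi-indices here are shorter than $\alpha$, and $\beta_1,\ldots,\beta_i$ are nonzero. If $i+m\ge1$, such a term is $\prec r^{1-i}r^i$. If $i=m=0$, then $\beta$ and $\beta'$ are nonzero and the term is $\prec r^2$. Thus $Z\prec r$.

The left-hand side of \eqref{eq:lin} is the Jacobi operator of $g_s$ applied to $Y$. Since the curvature is negative, $(|Y|_{g_s})''\ge-|Z|_{g_s}$ in the sense of distributions. The boundary values of $Y$ are $\mathcal O(r)$, so $Y\prec r$ on $[0,1]$. By the equation, the second covariant derivative of $Y$ is then $\prec r$. Interpolation gives the same bound for the first one, hence for $Y'$. The claim about compositions follows from the chain rule.

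\textbf{2.} We have $d^2=g_s(c'(1),c'(1))$. The first variation formula reads $\partial_qd=g_s(c'(1),\cdot)/d$ and $\partial_pd=-g_s(c'(0),\cdot)/d$. For $|\alpha|\ge1$, the operator $\D^\alpha$ applied to a coefficient of $g_s$ gives $\mathcal O(r)$. So (2) follows from (1).

\textbf{3.} We have $\Theta=j(1)$, where $j''=\mathfrak qj$, $j(0)=0$, $j'(0)=1$ and $\mathfrak q(\sigma)=-d^2K_s(c(\sigma))\ge0$. Thus $j$ is increasing and $\Theta\ge1$. The coefficient $\mathfrak q$ is tame by the previous steps.

Let us show by induction that $\D^\alpha j\prec j$. For $|\alpha|\ge1$, the function $z=\D^\alpha j$ has zero Cauchy data and solves $z''-\mathfrak qz=f$ with $f\prec j$. Since $(z'j-zj')'=jf$ and $j$ is increasing,
\[(z/j)'(\sigma)=j(\sigma)^{-2}\int_0^\sigma jf\prec1 .\]
As $z/j$ tends to $0$ at $\sigma=0$, we get $z\prec j$. Hence $\log\Theta$ is tame.
\end{proof}

\subsection{Dependence of closed geodesics on the parameter}\label{ss:closed}
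For $a\in\Gamma\setminus\{1\}$, set $D_a(p):=d(p,ap)$. This function is convex along $g_s$-geodesics. It attains its minimum $L$ exactly on the axis of $a$, which covers a closed geodesic $\gamma_s$ of length $L\ge\ell_0/2$. For $p$ on the axis, let $H(p)$ be the second derivative of $D_a$ along the unit speed $g_s$-geodesic normal to the axis.

\begin{lem}\label{lem:closed}
Assume that $L\le T+1$.
\begin{enumerate}
\item $H$ lies between two positive constants, and $L\,\Theta(p,ap)H(p)=|\det(I-P_{\gamma_s})|$.
\item Near any given $s_0$, one period of the axis has a constant speed parametrization by $[0,1]$ whose position and velocity satisfy $\partial_s^m(\,\cdot\,)\prec r$ at $s_0$, for all $m\ge1$.
\item Let $f$ be a tame $a$-invariant function on $\tM$, independent of $s$, and let $\tau$ be the time spent in $\operatorname{supp}f$ by one period of the axis. Then $\partial_s^m\int_{\gamma_s}f\,\dd\ell_{g_s}\prec\tau$ for all $m\ge0$.
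\end{enumerate}
\end{lem}

\begin{proof}
\textbf{1.} Let $Y$ be the normal Jacobi field with $Y(0)=Y(L)=1$. The second variation formula gives
\[H=\int_0^L(Y'^2-K_sY^2)=Y'(L)-Y'(0).\]
The integral is bounded below because $K_s$ is bounded away from $0$ and $L\ge\ell_0/2$. It is bounded above because $Y$ minimizes it among fields with the same boundary values.

Let $(P_{ij})$ be the matrix of $P_{\gamma_s}$ acting on $(Y,Y')$. Then $P_{12}=L\Theta(p,ap)$. Since the determinant is $1$, we find $Y'(0)=(1-P_{11})/P_{12}$ and $Y'(L)=(P_{22}-1)/P_{12}$. This proves (1).

\textbf{2.} Let $y\mapsto p(y)$ be a unit speed $\bar g$-geodesic which meets the $g_{s_0}$-axis orthogonally at $y=0$, and set
\[\Psi(z,s):=r^{-1}\partial_y\big[D_a(p(y))\big]_{y=rz}.\]
By Proposition \ref{prop:seg}(2), all derivatives of $\Psi$ of positive order are $\prec1$. At $(0,s_0)$ we have $\Psi=0$, and $\partial_z\Psi$ is comparable to $H$. For $s$ near $s_0$, the axis passes through a point $p_s=p(rz(s))$ close to $p(0)$, and $\Psi(z(s),s)=0$. Implicit differentiation gives $z^{(m)}(s_0)\prec1$. By Proposition \ref{prop:seg}(1), the parametrization $c(\sigma;p_s,ap_s,s)$ has the property stated in (2).

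\textbf{3.} Write the integral in this parametrization. The $s$-derivatives of the integrand at $s_0$ are $\prec1$, and they vanish where the curve is outside $\operatorname{supp}f$.
\end{proof}

\subsection{Separation of periodic orbits}
This subsection concerns only $\bar g$ and its geodesic flow $\Phi^t$. Let $\mathfrak u>0$ be the unstable solution of the Riccati equation, a H\"older function on $SM$. We have $J_\gamma=\exp\int_\gamma\mathfrak u$. Since $\dd\Phi^t$ preserves area transversally to the flow,
\begin{equation}\label{eq:dPhi}
\|\dd\Phi^t(v)\|\lesssim\exp\Big|\int_0^t\mathfrak u(\Phi^\sigma v)\,\dd\sigma\Big|\qquad\text{for all }t\in\R .
\end{equation}
The next lemma refines the separation lemma of \cite[\S2.2]{JPT08}, by measuring distances in terms of the multiplier.

\begin{lem}\label{lem:sep}
For every $\eta>0$ there is $c_\eta>0$ with the following property. Let $a,a'\in\Gamma\setminus\{1\}$ have translation lengths $L,L'$ with $|L-L'|\le\ell_0/2$, and let $J$ be the multiplier of $a$. Let $v,v'$ be unit vectors tangent to the oriented axes of $a,a'$. If $\operatorname{dist}(v,v')\le c_\eta J^{-1/2-\eta}$, then $a=a'$.
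\end{lem}

\begin{proof}
Choose $\varepsilon_1\le\ell_0/8$ such that $\mathfrak u$ varies by a factor at most $1+2\eta$ on distances $\le\varepsilon_1$. Choose $t_+\in(0,L)$ with $\int_0^{t_+}\mathfrak u(\Phi^\sigma v)\dd\sigma=\frac12\log J$, and set $t_-=t_+-L$. By periodicity, the integral over $[t_-,0]$ is also $\frac12\log J$.

Flow a shortest path from $v$ to $v'$ forwards or backwards, for times in $[t_-,t_+]$. As long as its length has stayed below $\varepsilon_1$, \eqref{eq:dPhi} bounds this length by $CJ^{1/2+\eta}\operatorname{dist}(v,v')$, which is less than $\varepsilon_1/2$ if $c_\eta$ is small. By continuity, $\operatorname{dist}(\Phi^tv,\Phi^tv')\le\varepsilon_1$ on all of $[t_-,t_+]$.

Let $p,p'$ be the base points at time $t_-$. Then $\operatorname{dist}(p,p')\le\varepsilon_1$ and $\operatorname{dist}(ap,a'p')\le\varepsilon_1+\ell_0/2$. Hence $\operatorname{dist}(ap,a'p)<\ell_0$, which forces $a=a'$.
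\end{proof}

For closed geodesics $\kappa$ and $\gamma$, possibly equal, we define
\[\theta_{\kappa\gamma}:=\min\big(1,\inf\operatorname{dist}(v,v')\big),\]
where $v,v'\in S\tM$ range over the unit vectors tangent to two \emph{distinct} lines of $\tM$ covering $\kappa$ and $\gamma$ respectively.

\begin{prop}[A separated family]\label{prop:family}
Fix $\eta\in(0,\frac1{10})$. For arbitrarily large $X$, there exist $T\lesssim\log X$, tending to infinity with $X$, and a set $S$ of primitive closed geodesics such that
\[X^{1-2\eta}\le|S|\le X,\qquad J_\gamma\le X\quad\text{and}\quad|L_\gamma-T|\le\delta/4\quad\text{for }\gamma\in S .\]
Setting $\rho:=X^{-1/2-\eta}$ and $\mathcal P:=\{\kappa:|L_\kappa-T|\le2\delta\}$, we have moreover:
\begin{enumerate}
\item $\theta_{\kappa\gamma}\ge\rho$ for all $\kappa\in\mathcal P$ and $\gamma\in S$;
\item a ball of radius $\rho$ in $\tM$ meets $\mathcal O(\rho^{-1})$ lifts of elements of $S$;
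\item $\sum_{\gamma\in S}\theta_{\kappa\gamma}^{-2}\lesssim\rho^{-2}(\log X)^2$ for all $\kappa\in S$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{1.} We use two classical facts. First, $\Pr(-\mathfrak u)=0$ \cite{BR75}. Second, if $f$ is H\"older and $\Pr(f)>0$, the sum of $\exp\int_\gamma f$ over primitive periodic orbits diverges \cite{PP90}. For $\sigma<1$ we have $\Pr(-\sigma\mathfrak u)\ge(1-\sigma)\min\mathfrak u>0$, so $\sum J_\gamma^{-\sigma}=\infty$.

Hence there are arbitrarily large $X$ for which at least $X^{1-\eta}$ primitive closed geodesics have $J_\gamma\le X$. Their lengths are $\mathcal O(\log X)$, and the pigeonhole principle provides $T$ and $S$. Since $|S|\to\infty$, we have $T\to\infty$.

\textbf{2.} Lemma \ref{lem:sep}, applied with $\eta/2$ and to all orientations, gives (1). The lifts in (2) have tangent vectors which are $\rho$-separated and lie within $\mathcal O(\rho)$ of one fiber of $S\tM$. This fiber is a circle, which gives (2).

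\textbf{3.} Let $\rho\le\theta<1$. If $\gamma\in S\setminus\{\kappa\}$ and $\theta_{\kappa\gamma}\le\theta$, then an arc of length $\delta$ of an orbit over $\gamma$ stays within $C\theta$ of the two orbits over $\kappa$ in $SM$. The $\rho/2$-neighborhoods of these arcs are disjoint and have volume $\gtrsim\rho^2$. They lie in a set of volume $\mathcal O(T\theta^2)$. So there are $\mathcal O(T\theta^2/\rho^2)$ such $\gamma$. This bound also holds for $\theta=1$, because $|S|\le\rho^{-2}$. Summing over dyadic $\theta$ proves (3).
\end{proof}

\section{The trace formula}\label{sec:trace}

We return to Assumption \ref{ass}, and write $g=g_s$ and $\Delta=\Delta_g$. Fix an even function $\chi\in C^\infty_{\rm comp}((-\delta,\delta);[0,1])$ equal to $1$ on $[-\delta/2,\delta/2]$. Set $\chi_T=\chi(\cdot-T)$ and
\[F(g,\lambda):=\sum_j\int_\R\chi_T(t)\e^{\ii\lambda t}\cos(t\lambda_j)\,\dd t .\]
This section proves two statements about $F$.

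\begin{prop}[From the trace to the remainder]\label{prop:taub}
For each sign,
\[|F(g,\lambda)|\lesssim T\max\Big(1,\sup_{\lambda/2\le\mu\le2\lambda}\pm R_g(\mu)\Big).\]
\end{prop}

\begin{prop}[Long time trace formula]\label{prop:trace}
We have
\[F(g,\lambda)=\sum_{L_\gamma\le T+1}A_\gamma\e^{\ii\lambda L_\gamma}+\mathcal O(1),\]
where $\gamma$ runs over the closed geodesics of $g$. The amplitude $A_\gamma=A_\gamma(g,\lambda,T)$ vanishes unless $L_\gamma\in\operatorname{supp}\chi_T$. It satisfies $\partial_s^mA_\gamma\prec1$ for all $m\ge0$, and
\begin{equation}\label{eq:lead}
A_\gamma=\frac{L_\gamma^\#}{|\det(I-P_\gamma)|^{1/2}}\big(\chi_T(L_\gamma)+\mathcal O(\lambda^{-1/6})\big).
\end{equation}
\end{prop}

\subsection{The Hadamard parametrix}
We recall the construction of \cite[\S17.4]{HorIII}, which is global on $\tM$ as in \cite{Ber77}. Let
\[E_\nu(t,d):=\mathbf 1_{t>0}\,\frac{(t^2-d^2)_+^{\nu-1/2}}{2^{2\nu+1}\sqrt\pi\,\Gamma(\nu+\frac12)} .\]
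With $\Delta$ acting on the second variable, define
\begin{equation}\label{eq:transport}
u_0=\Theta^{-1/2},\qquad u_\nu(p,q)=-u_0(p,q)\int_0^1\sigma^{\nu-1}\frac{\Delta u_{\nu-1}}{u_0}(p,c(\sigma))\,\dd\sigma .
\end{equation}
Then $(\partial_t^2+\Delta)\sum_{\nu\le n}u_\nu E_\nu(t,d)=\delta_0(t)\delta_p+(\Delta u_n)E_n(t,d)$. Also $u_1(p,p)=K_s(p)/3$. Proposition \ref{prop:seg} and an induction in \eqref{eq:transport} show that
\begin{equation}\label{eq:unu}
0<u_0\le1,\qquad\log u_0\ \text{ and }\ r^{2\nu}u_\nu/u_0\ \text{ are tame}.
\end{equation}

\begin{lem}[Control of the remainder]\label{lem:param}
Let $n\ge5$. The kernel of $\mathbf 1_{t>0}\sin(t\sqrt\Delta)/\sqrt\Delta$ on $M$ equals
\[\sum_{a\in\Gamma}\sum_{\nu\le n}u_\nu(p,aq)E_\nu(t,d(p,aq))+\mathcal R_n(t,p,q),\]
where $\mathcal R_n$ vanishes for $t\le0$ and is $C^{n-3}$ in $t$, with
\[\partial_t^m\mathcal R_n\prec\e^{C_1T}r^{-2n-2}\qquad\text{for }t\le T+1,\ m\le n-3 .\]
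\end{lem}

\begin{proof}
Fix $p$. We have $(\partial_t^2+\Delta)\mathcal R_n=f$, where $-f$ is the sum over $\Gamma$ of $(\Delta u_n)E_n$. By \eqref{eq:count} and \eqref{eq:unu}, $\partial_t^mf\prec\e^{C_1T}r^{-2n-2}$ for $m\le n-1$. Duhamel's formula gives the same bound for $\|\partial_t^m\mathcal R_n\|_{L^2}$. For $m\le n-3$, it therefore holds for the $L^2$ norm of
\[\Delta_{\bar g}\partial_t^m\mathcal R_n=\e^{2\varphi_s}(\partial_t^mf-\partial_t^{m+2}\mathcal R_n).\]
We conclude by the Sobolev embedding $H^2(M,\bar g)\subset C^0(M)$.
\end{proof}

Since $\lambda r^2\ge\lambda^{1/5}$ and $C_1$ does not depend on $n$, we can fix $n=n(\bar g,\mathfrak c)$ so large that
\begin{equation}\label{eq:n}
(\lambda r^2)^{-n}\e^{C_1T}\le\lambda^{-10}.
\end{equation}

\subsection{The short time trace}
\begin{proof}[Proof of Proposition \ref{prop:taub}]
Let $R$ be the odd extension of $R_g$ to $\R$. By the min-max principle, $R(\mu)=\mathcal O(1+\mu^2)$ uniformly in $g$. We write $\widehat f(\xi)=\int f(t)\e^{\ii t\xi}\dd t$.

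\textbf{1.} There is an even Schwartz function $w\ge|\widehat\chi|+|\widehat\chi\,'|$ with $\widehat w$ supported in $(-\delta,\delta)$. To see this, take an even Schwartz function $w_0\ge0$ with $\widehat w_0$ supported there and $w_0\ge1$ on some interval $[-b,b]$. Then convolve $w_0/2b$ with $\mu\mapsto\sup_{[\mu-b,\mu+b]}(|\widehat\chi|+|\widehat\chi\,'|)$.

\textbf{2.} We claim that $R*w(\lambda)=\mathcal O(1)$. For $|t|<\delta$, only $a=1$ contributes on the diagonal in Lemma \ref{lem:param}. The term $\nu=0$ is the Euclidean wave kernel, and it accounts exactly for the Weyl term. For $\nu\ge1$, the odd extension of $E_\nu(t,0)$ is a multiple of $t^{2\nu-1}$, equal to $t/4\pi$ when $\nu=1$.

Thus the Fourier transform of $\dd R$ equals $2Q$ on $(-\delta,\delta)$, where $Q$ is even and $\|Q\|_{C^{n-4}}\prec\e^{C_1T}r^{-2n-2}$. The value $Q(0)=\frac1{12\pi}\int K_s\,\dd A_g$ is a constant, by the Gauss--Bonnet theorem. Since $R*w$ is odd,
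\[R*w(\lambda)=\frac{Q(0)}\pi\int\widehat w(t)\frac{\sin\lambda t}{t}\dd t+\frac1\pi\int\widehat w(t)\frac{Q(t)-Q(0)}t\sin(\lambda t)\,\dd t .\]
The first term is bounded. So is the second, by $n-5$ integrations by parts and \eqref{eq:n}.

\textbf{3.} We have $F=\frac12\sum_{j,\pm}\widehat{\chi_T}(\lambda\pm\lambda_j)$. As $\chi_T$ vanishes near $0$, we have $\int\widehat{\chi_T}(\lambda-\mu)\mu\,\dd\mu=0$, and therefore $\int\widehat{\chi_T}(\lambda-\mu)|\mu|\,\dd\mu=\mathcal O(1)$. Hence $F=\frac12\widehat{\chi_T}'*R(\lambda)+\mathcal O(1)$. Since $|\widehat{\chi_T}'|\le Tw$, we get
\[|F|\lesssim1+T\,(|R|*w)(\lambda).\]
Now write $|R|=2\max(\pm R,0)\mp R$, and use step 2 and the rapid decay of $w$.
\end{proof}

\subsection{The long time trace}
\begin{proof}[Proof of Proposition \ref{prop:trace}]
\textbf{1.} We differentiate the formula of Lemma \ref{lem:param} in $t$, pair it with $\chi_T(t)\e^{\ii\lambda t}$, and integrate over the diagonal. After $n-4$ integrations by parts in $t$, \eqref{eq:n} shows that $\mathcal R_n$ contributes $\mathcal O(1)$. The term $a=1$ is polynomial in $t$ on $\operatorname{supp}\chi_T$, and contributes $\mathcal O(\lambda^{-\infty})$.

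For $\ell_0/2\le d\le T+1$, substitute $t=d+v$ and use the asymptotic expansion of the Fourier transform of $v_+^{\nu-1/2}$ times a smooth function. Up to an error $\prec\lambda^{-n}$, this gives
\[\int\chi_T(t)\e^{\ii\lambda t}\partial_tE_\nu(t,d)\,\dd t=\lambda^{1/2-\nu}\e^{\ii\lambda d}b_\nu(d).\]
Here $b_\nu$ is supported in $\operatorname{supp}\chi_T$, all its derivatives are $\prec1$, and
\[b_0(d)-\e^{-\ii\pi/4}(8\pi d)^{-1/2}\chi_T(d)\prec\lambda^{-1}.\]
For $d>T+1$ the integral vanishes. The errors add up to $\mathcal O(1)$, by \eqref{eq:count}, \eqref{eq:unu} and \eqref{eq:n}. Grouping the elements of $\Gamma$ into conjugacy classes, we obtain
\begin{equation}\label{eq:unfold}
F=\sum_{[a]\ne1}\lambda^{1/2}\int_{\tM/\Gamma_a}\e^{\ii\lambda D_a}\mathfrak b_a\,\dd A_g+\mathcal O(1),\qquad\mathfrak b_a(p):=\sum_{\nu\le n}\lambda^{-\nu}u_\nu(p,ap)b_\nu(D_a(p)),
\end{equation}
where $\Gamma_a$ is the centralizer of $a$. The function $\mathfrak b_a(p)/u_0(p,ap)$ is tame.

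\textbf{2.} On the cylinder $\tM/\Gamma_a$ we use $g$-Fermi coordinates $(x,y)\in(\R/L^\#\mathbf Z)\times\R$ about the axis, so that $\dd A_g=\mathfrak j\,\dd x\dd y$. The equation $\partial_y^2\mathfrak j=-K_s\mathfrak j$ gives $(r\partial_y)^i\mathfrak j\prec\mathfrak j$. Fix $x$, put $y=rz$, and write
\[D_a=L+r^2\phi(z).\]
The function $\phi$ is convex, with $\phi(0)=\phi'(0)=0$ and $\phi''(0)=H$. Its second derivative is the $g$-Hessian of $D_a$ evaluated on $\partial_y$, and this Hessian has tame coefficients by Proposition \ref{prop:seg}(2). So $\phi^{(i)}\prec1$ for all $i\ge2$, on the interval $\{D_a\le T+2\}$. By convexity, $|\phi'(z)|\gtrsim\min(|z|,(\log\lambda)^{-C})$.

We apply stationary phase \cite[Theorem 7.7.5]{HorI} near $z=0$, with large parameter $\lambda r^2$, and integrate by parts elsewhere. Only finitely many derivatives are involved, and dilating $z$ by a power of $\log\lambda$ makes the estimates uniform. The expansion to order $n$ leaves an error
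\[\prec\lambda^{1/2}(\lambda r^2)^{-n}\Big(1+\int_{D_a\le T+1}\mathfrak j\,\dd y\Big).\]
By \eqref{eq:count}, the sets $\{D_a\le T+1\}$ have total area $\mathcal O(\e^{C_1T})$. After integration in $x$ and summation over $[a]$, the errors are thus $\mathcal O(1)$.

\textbf{3.} The main term for the class $[a]$ is $\e^{\ii\lambda L}\int_0^{L^\#}\mathfrak a(x)\dd x$. Here $H^{1/2}\mathfrak a$ is a universal polynomial in $H^{-1}$, $(\lambda r^2)^{-1}$ and the $z$-jets at $0$ of $\phi''$, $\mathfrak j$ and $\mathfrak b_a$. It is linear in the jet of $\mathfrak b_a$, so it vanishes unless $L\in\operatorname{supp}\chi_T$. By Lemma \ref{lem:closed}(1), the leading part of $\mathfrak a$ is
\[\Big(\frac{2\pi}H\Big)^{1/2}\frac{\chi_T(L)}{(8\pi L\Theta)^{1/2}}=\frac{\chi_T(L)}{2|\det(I-P_\gamma)|^{1/2}},\]
and the other terms are $\prec(\lambda r^2)^{-1}|\det(I-P_\gamma)|^{-1/2}$.

Each closed geodesic $\gamma$ corresponds to two classes $[a]$ and $[a^{-1}]$. We define $A_\gamma$ as the sum of the two integrals of $\mathfrak a$, which gives \eqref{eq:lead}. Finally, the jets above are polynomials in the unit normal to the axis, with tame coefficients evaluated on the axis. Since $H$ is bounded below, Lemma \ref{lem:closed}(2) gives $\partial_s^mA_\gamma\prec1$.
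\end{proof}

\section{Perturbations along periodic orbits}\label{sec:tubes}

\subsection{The setting}
Fix $k\ge2$ and a small $\eta>0$. Let $X,T,S,\mathcal P,\rho$ be given by Proposition \ref{prop:family}, with $X$ large. We set
\begin{equation}\label{eq:param}
\Lambda:=X^\eta,\qquad r:=\rho\Lambda^{-2},\qquad\lambda:=\Lambda^4\rho^{-1/2}r^{-k}=\Lambda^3r^{-k-1/2}.
\end{equation}
These are fixed powers of $X$. We have $r\ge\lambda^{-2/5}$ and $T\lesssim\log\lambda$.

Let $\zeta\in C^\infty_{\rm comp}((-1,1);[0,1])$ be even and equal to $1$ on $[-\frac12,\frac12]$. For $\gamma\in S$, the $\Gamma$-invariant function
\[\psi_\gamma(p):=\frac1{L_\gamma(\bar g)}\sum_{\tilde\gamma\text{ lift of }\gamma}\zeta\Big(\frac{\operatorname{dist}(p,\tilde\gamma)}r\Big)\]
descends to $M$. A unit ball of $\tM$ meets $\mathcal O(T)$ lifts of $\gamma$, so $\|\psi_\gamma\|_{C^i}\lesssim r^{-i}$. For $\omega\in[-1,1]^S$, define
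\[V_\omega:=\sum_{\gamma\in S}\omega_\gamma\psi_\gamma,\qquad\varphi_\omega:=\Lambda\lambda^{-1}V_\omega,\qquad g_\omega:=\e^{2\varphi_\omega}\bar g .\]
We only use parameters in the convex set
\[G:=\big\{\omega\in[-1,1]^S:\|V_\omega\|_\infty\le\Lambda\rho^{-1/2}\big\}.\]

\begin{lem}[Size of the perturbation]\label{lem:size}
For $\omega\in G$ and all $i\ge0$, one has $\|\varphi_\omega\|_{C^i}\lesssim\Lambda^{-1}r^{k-i}$.
\end{lem}

\begin{proof}
Proposition \ref{prop:family}(2) gives $\|V_\omega\|_{C^m}\lesssim\rho^{-1}r^{-m}$ for every $m$. By interpolation,
\[\|V_\omega\|_{C^i}\lesssim\|V_\omega\|_\infty^{1-i/m}\|V_\omega\|_{C^m}^{i/m}\lesssim\Lambda\rho^{-1/2}r^{-i}\rho^{-i/(2m)} .\]
Take $m\ge i$ so large that $\rho^{-i/(2m)}\le\Lambda$, and use \eqref{eq:param}.
\end{proof}

Note also that $\Lambda\lambda^{-1}\le\Lambda^{-2}r^2$. Hence, for $\omega\in G$ and $\gamma\in S$, the pair $(\varphi,\psi)=(\varphi_\omega,\Lambda\lambda^{-1}\psi_\gamma)$ satisfies Assumption \ref{ass} with uniform constants. The derivative in $s$ is then $\partial_\gamma:=\partial/\partial\omega_\gamma$.

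For $\kappa\in\mathcal P$, let $L_\kappa(\omega)$ and $A_\kappa(\omega)$ be the length and amplitude of $\kappa$ for $g_\omega$. Closed geodesics minimize length in their homotopy classes, so
\begin{equation}\label{eq:length}
L_\kappa(\omega)=L_\kappa(0)\big(1+\mathcal O(\Lambda^{-1}r^2)\big).
\end{equation}
This holds for all classes, so only elements of $\mathcal P$ contribute to the trace formula for $g_\omega$.

\subsection{Estimates on the phases}
Set $\omega_\kappa:=0$ for $\kappa\in\mathcal P\setminus S$, and define
\[\Pi_\kappa(\omega):=\lambda L_\kappa(\omega)-\Lambda\omega_\kappa\qquad(\kappa\in\mathcal P).\]

\begin{prop}\label{prop:phase}
On $G$, for $\kappa\in\mathcal P$, $\gamma\in S$ and $m\ge1$, one has $\partial_\gamma^m\Pi_\kappa\prec\Lambda r/\theta_{\kappa\gamma}\le\Lambda^{-1}$.
\end{prop}

\begin{proof}
\textbf{1.} Let $a\in\Gamma$ represent $\kappa$. Let $\tilde\kappa$ be its $\bar g$-axis, and $c$ its unit speed $g_\omega$-axis. The signed distance from $c$ to $\tilde\kappa$ is periodic. By Lemma \ref{lem:max}, this function and its second derivative are $\mathcal O(\|\dd\varphi_\omega\|_\infty)$, and hence so is its first derivative. By Lemma \ref{lem:size},
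\begin{equation}\label{eq:close}
\text{the direction of $c$ stays within $\mathcal O(r/\Lambda)$ of the unit vectors tangent to $\tilde\kappa$.}
\end{equation}

\textbf{2.} Let $\tilde\gamma\ne\tilde\kappa$ be a lift of $\gamma$, and let $y(\sigma)$ be the signed distance from $c(\sigma)$ to $\tilde\gamma$. By Lemma \ref{lem:max}, $|y|$ has no local maximum above $r$, so $\{|y|\le r\}$ is an interval. On this interval, the direction of $c$ is within $\mathcal O(r+|y'|)$ of a unit vector tangent to $\tilde\gamma$. With \eqref{eq:close}, this gives $\theta_{\kappa\gamma}\lesssim r+|y'|$.

Since $r\le\Lambda^{-2}\theta_{\kappa\gamma}$, we deduce $|y'|\gtrsim\theta_{\kappa\gamma}$, and the interval has length $\mathcal O(r/\theta_{\kappa\gamma})$. One period of $c$ comes within distance $r$ of $\mathcal O(T^2)$ lifts of $\gamma$. So it spends a time $\prec r/\theta_{\kappa\gamma}$ in the support of
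\[f:=\frac1{L_\gamma(0)}\sum_{\tilde\gamma\ne\tilde\kappa}\zeta\big(\operatorname{dist}(\cdot,\tilde\gamma)/r\big),\]
which is tame and $a$-invariant.

\textbf{3.} The first variation formula gives $\lambda\partial_\gamma L_\kappa=\Lambda\int_c\psi_\gamma\,\dd\ell_{g_\omega}$, the integral being over one period. If $\kappa\ne\gamma$, then $\tilde\kappa$ is not a lift of $\gamma$, because $\gamma$ is primitive and its iterates are not in $\mathcal P$. So $\psi_\gamma=f$, and Lemma \ref{lem:closed}(3) gives the result.

If $\kappa=\gamma$, then by \eqref{eq:close} the omitted term equals $1/L_\gamma(0)$ in a neighborhood of $c$. Hence
\[\partial_\gamma\Pi_\gamma=\Lambda\Big(\frac{L_\gamma(\omega)}{L_\gamma(0)}-1\Big)+\Lambda\int_cf\,\dd\ell_{g_\omega}.\]
The second term is treated as before. The first is $\mathcal O(r^2)$ by \eqref{eq:length}, and its derivatives are $\prec\Lambda^2\lambda^{-1}\le r^2$ by Lemma \ref{lem:closed}(3) applied to $\psi_\gamma$.
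\end{proof}

\subsection{Estimates on the amplitudes}
Let $\bar A_\kappa:=L_\kappa^\#|\det(I-P_\kappa)|^{-1/2}$, computed for $\bar g$. For $\kappa\in S$ we have $\bar A_\kappa\ge X^{-1/2}$, and therefore
\begin{equation}\label{eq:total}
\sum_{\kappa\in S}\bar A_\kappa\ge X^{1/2-2\eta}.
\end{equation}

\begin{lem}\label{lem:amp}
As $X\to\infty$, one has $A_\kappa(\omega)=(1+o(1))\bar A_\kappa$, uniformly in $\kappa\in S$ and $\omega\in G$.
\end{lem}

\begin{proof}
By \eqref{eq:length}, $\chi_T(L_\kappa(\omega))=1$. In view of \eqref{eq:lead}, it remains to compare the multipliers.

Parametrize the closed geodesics of $g_\omega$ and $\bar g$ at constant speed by $[0,L_\kappa(0)]$. By \eqref{eq:length} and \eqref{eq:close}, this can be done so that they stay $\mathcal O(Tr)$-close. Since $\|\varphi_\omega\|_{C^2}\lesssim\Lambda^{-1}$, their Jacobi equations $Y''=\mathfrak qY$ and $Y''=\bar{\mathfrak q}Y$ satisfy $\mathfrak q-\bar{\mathfrak q}=\mathcal O(\Lambda^{-1})$.

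Let $v,\bar v$ be the positive periodic solutions of $v'+v^2=\mathfrak q$ and $\bar v'+\bar v^2=\bar{\mathfrak q}$. At an extremum of $v-\bar v$, we have $(v-\bar v)(v+\bar v)=\mathfrak q-\bar{\mathfrak q}$. Since $\bar v\ge\min\mathfrak u$, it follows that $v-\bar v=\mathcal O(\Lambda^{-1})$. Thus $\log J_\kappa=\int v$ changes by $\mathcal O(T/\Lambda)=o(1)$.
\end{proof}

Set $f_\kappa:=A_\kappa\e^{\ii\Pi_\kappa}$. Propositions \ref{prop:trace} and \ref{prop:phase} show that on $G$,
\begin{equation}\label{eq:model}
F(g_\omega,\lambda)=\sum_{\kappa\in\mathcal P}\e^{\ii\Lambda\omega_\kappa}f_\kappa(\omega)+\mathcal O(1),\qquad\partial_\gamma^mf_\kappa\prec1\quad(\gamma\in S,\ m\ge0).
\end{equation}

\section{Aligning the phases}\label{sec:align}

\subsection{Oscillating product measures}
Let the $\omega_\gamma$, $\gamma\in S$, be independent random variables with a fixed even density in $C^\infty_{\rm comp}((-1,1))$. We denote the expectation by $\E$. For $\vartheta\in\R^S$ and $S'\subset S$, consider the Riesz product
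\[W_\vartheta^{S'}(\omega):=\prod_{\gamma\in S'}\big(1+\cos(\Lambda\omega_\gamma+\vartheta_\gamma)\big)\ge0 .\]
It plays the role of the resonator in Soundararajan's method \cite{Sou08}.

\begin{lem}\label{lem:hoeff}
Uniformly in $\vartheta$ and $S'$,
\[\E W_\vartheta^{S'}=1+\mathcal O(\lambda^{-\infty}),\qquad\E\big[W_\vartheta^{S'}\mathbf 1_{\|V_\omega\|_\infty>\frac12\Lambda\rho^{-1/2}}\big]=\mathcal O(\lambda^{-\infty}).\]
\end{lem}

\begin{proof}
Each factor has expectation $1+\mathcal O(\lambda^{-\infty})$, by integration by parts, and there are at most $X$ factors. This proves the first claim.

Under the probability measure with density proportional to $W_\vartheta^{S'}$, the $\omega_\gamma$ are still independent, and their means are $\mathcal O(\lambda^{-\infty})$. By Proposition \ref{prop:family}(2), $V_\omega(p)$ is a sum of $\mathcal O(\rho^{-1})$ bounded independent terms. By Hoeffding's inequality \cite[Theorem 2.8]{BLM13}, $|V_\omega(p)|>\frac14\Lambda\rho^{-1/2}$ has probability at most $2\e^{-\Lambda^2/C}$. Since $|\nabla V_\omega|\lesssim(r\rho)^{-1}$ for every $\omega$, a union bound over an $r\rho$-net of $M$ gives the second claim.
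\end{proof}

The next lemma is proved by replacing one factor at a time, as in Lindeberg's method.

\begin{lem}\label{lem:swap}
Uniformly in $\vartheta$ and $\kappa\in\mathcal P$, up to an error $\mathcal O(\lambda^{-\infty})$,
\[\E\big[\mathbf 1_GW_\vartheta^S\e^{\ii\Lambda\omega_\kappa}f_\kappa\big]=
\begin{cases}\frac12\e^{-\ii\vartheta_\kappa}\E[\mathbf 1_Gf_\kappa]&\text{if }\kappa\in S,\\ \E[\mathbf 1_Gf_\kappa]&\text{if }\kappa\notin S.\end{cases}\]
\end{lem}

\begin{proof}
Write $W_\vartheta^S\e^{\ii\Lambda\omega_\kappa}=\prod_{\gamma\in S}p_\gamma(\Lambda\omega_\gamma)$, where each $p_\gamma$ is a trigonometric polynomial of degree at most $2$. Its constant term $p_\gamma^0$ is $1$ if $\gamma\ne\kappa$, and $\frac12\e^{-\ii\vartheta_\kappa}$ if $\gamma=\kappa$. After ordering $S$, we have
\[\prod_\gamma p_\gamma-\prod_\gamma p_\gamma^0=\sum_\gamma(p_\gamma-p_\gamma^0)U_\gamma,\qquad U_\gamma:=\prod_{\gamma'<\gamma}p^0_{\gamma'}\prod_{\gamma'>\gamma}p_{\gamma'} .\]
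The factor $U_\gamma$ does not depend on $\omega_\gamma$, and $|U_\gamma|\le W_\vartheta^{S'}$ with $S'=\{\gamma'>\gamma\}$. It suffices to show that $\E[\mathbf 1_Gf_\kappa(p_\gamma-p_\gamma^0)U_\gamma]=\mathcal O(\lambda^{-\infty})$.

Fix all variables except $\omega_\gamma$, which then describes a segment. If this segment lies in $G$, we integrate by parts in $\omega_\gamma$. The frequencies of $p_\gamma(\Lambda\omega_\gamma)-p_\gamma^0$ have modulus at least $\Lambda$, so \eqref{eq:model} shows that the integral in $\omega_\gamma$ is $\mathcal O(\lambda^{-\infty})|U_\gamma|$. If the segment leaves $G$, then $\|V_\omega\|_\infty>\frac12\Lambda\rho^{-1/2}$ on all of it, because $\|\psi_\gamma\|_\infty\lesssim1$. In both cases we conclude by Lemma \ref{lem:hoeff}.
\end{proof}

\begin{lem}\label{lem:mean}
For $X$ large and $\kappa\in S$, one has $|\E[\mathbf 1_Gf_\kappa]|\ge\frac12\bar A_\kappa$.
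\end{lem}

\begin{proof}
Let $Z=\mathbf 1_G\e^{\ii\Pi_\kappa}$, and let $Z^{(\gamma)}$ be obtained by replacing $\omega_\gamma$ with an independent copy. The Efron--Stein inequality \cite[Theorem 3.1]{BLM13} states that
\[\E|Z-\E Z|^2\le\frac12\sum_{\gamma\in S}\E|Z-Z^{(\gamma)}|^2 .\]
By Lemma \ref{lem:hoeff} with $S'=\varnothing$, both parameters lie in $G$ except with probability $\mathcal O(\lambda^{-\infty})$. The segment joining them then lies in $G$. Propositions \ref{prop:phase} and \ref{prop:family}(3) yield
\[\E|Z-\E Z|^2\prec\Lambda^2r^2\sum_{\gamma\in S}\theta_{\kappa\gamma}^{-2}\prec\Lambda^2r^2\rho^{-2}=\Lambda^{-2}.\]
Since $\E|Z|^2\to1$, we get $|\E Z|\to1$. The claim follows from Lemma \ref{lem:amp}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:pert}}
By \eqref{eq:count}, $|\mathcal P|$ is bounded by a power of $\lambda$. So \eqref{eq:model} and Lemma \ref{lem:swap} give
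\[\E\big[\mathbf 1_GW_\vartheta^SF(g_\omega,\lambda)\big]=\sum_{\kappa\in\mathcal P\setminus S}\E[\mathbf 1_Gf_\kappa]+\frac12\sum_{\kappa\in S}\e^{-\ii\vartheta_\kappa}\E[\mathbf 1_Gf_\kappa]+\mathcal O(1).\]
The first sum does not depend on $\vartheta$. Choose $\vartheta$ so that every term of the second sum is positive, and subtract the same identity for $\vartheta+(\pi,\ldots,\pi)$. By Lemmas \ref{lem:hoeff} and \ref{lem:mean} and by \eqref{eq:total}, we obtain for large $X$
\[3\max_{\omega\in G}|F(g_\omega,\lambda)|\ge\frac12X^{1/2-2\eta}-\mathcal O(1).\]
Let $\omega$ attain the maximum. By Proposition \ref{prop:taub}, for both signs,
\[\sup_{\lambda/2\le\mu\le2\lambda}\pm R_{g_\omega}(\mu)\gtrsim\frac{X^{1/2-2\eta}}{\log X}.\]
By \eqref{eq:param}, $\lambda=X^{3\eta+(k+1/2)(1/2+3\eta)}$, and this exponent tends to $(2k+1)/4$ as $\eta\to0$. Given $b<\frac2{2k+1}$, we can thus fix $\eta$ so that both suprema exceed $\lambda^b$ for large $X$. Finally, $\|\varphi_\omega\|_{C^k}\lesssim X^{-\eta}$ by Lemma \ref{lem:size}, and $X$ can be taken arbitrarily large. \qed

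\section{Lower bounds for a fixed metric}\label{sec:end}

\subsection{Proof of Theorems \ref{thm:Ck} and \ref{thm:smooth}}
For a positive function $\Upsilon$ and an integer $m$, set
\[\mathcal U^\pm_m(\Upsilon):=\big\{g\in\mathcal M^k:\ \pm R_g(\mu)>\Upsilon(\mu)\text{ for some }\mu>m\text{ with }\mu^2\notin\operatorname{Spec}\Delta_g\big\}.\]
By the min-max principle, each eigenvalue depends continuously on $g$ in the $C^0$ topology. So does the area, and hence these sets are open. Any metric lying in all of them satisfies $R_g=\Omega_\pm(\Upsilon)$. It remains to prove density. Since $R_g$ is right continuous, the points $\mu$ provided by Theorem \ref{thm:pert} can be moved slightly so that $\mu^2$ is not an eigenvalue.

Suppose $k<\infty$, and let $\Upsilon(\mu)=\mu^b$ with $b\in(0,\frac2{2k+1})$ rational. Theorem \ref{thm:pert}, applied with a slightly larger exponent, shows that the closure of $\mathcal U_m^\pm(\Upsilon)$ contains $\mathcal M^\infty$, which is dense in $\mathcal M^k$. Intersecting over $b$, $m$ and the two signs proves Theorem \ref{thm:Ck}.

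Suppose $k=\infty$, and let $\Upsilon$ be as in Theorem \ref{thm:smooth}. A neighborhood of $\bar g$ in $\mathcal M^\infty$ contains all smooth metrics which are $C^{k'}$-close to $\bar g$, for some finite $k'\ge2$. Apply Theorem \ref{thm:pert} with this $k'$ and $b=1/(2k'+1)$. Since $\Upsilon(\mu)=o(\mu^b)$, the neighborhood meets $\mathcal U_m^\pm(\Upsilon)$. This proves Theorem \ref{thm:smooth}. \qed

\subsection{Proof of Theorem \ref{thm:all}}
Here we keep $g=\bar g$ and vary $\lambda$. Following an idea of Soundararajan \cite{Sou03}, we align only the phases of $S$, and use the positivity of the amplitudes to discard the other terms.

\textbf{1.} Let $X,T,S,\mathcal P$ be as in Proposition \ref{prop:family}. Apply Proposition \ref{prop:trace} with $\varphi=\psi=0$ and $r=1$. By \eqref{eq:count} and \eqref{eq:lead}, there is a constant $C_2$ such that for all $\lambda\ge X^{C_2}$,
\[\operatorname{Re}F(\bar g,\lambda)=\Sigma(\lambda)+\mathcal O(1),\qquad\Sigma(\lambda):=\sum_{\kappa\in\mathcal P}\chi_T(L_\kappa)\bar A_\kappa\cos(\lambda L_\kappa).\]

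\textbf{2.} Set $Y=4^X$, and define
\[W(\lambda):=\prod_{\gamma\in S}(1+\cos\lambda L_\gamma),\qquad\langle f\rangle:=\frac1Y\int_{-Y}^Yf(\lambda)\Big(1-\frac{|\lambda|}Y\Big)\dd\lambda .\]
We have $\langle\e^{\ii\lambda t}\rangle\ge0$ for all $t\in\R$, so any product of cosines has nonnegative average. Therefore $\langle W\rangle\ge1$, and $\langle W\cos\lambda L_\kappa\rangle\ge0$ for all $\kappa$. For $\gamma\in S$, the identity
\[(1+\cos x)\big(\cos x-\tfrac12\big)=\tfrac12(\cos x+\cos2x)\]
improves this to $\langle W\cos\lambda L_\gamma\rangle\ge\frac12\langle W\rangle$. With \eqref{eq:total}, we get $\langle W\Sigma\rangle\ge\frac12X^{1/2-2\eta}\langle W\rangle$.

\textbf{3.} Since $W\le2^X$ and $\Sigma$ is bounded by a power of $X$, the range $|\lambda|\le X^{C_2}$ contributes $o(1)$ to $\langle W\Sigma\rangle$. As $W\ge0$ and $\Sigma$ is even, some $\lambda\in[X^{C_2},4^X]$ satisfies $\Sigma(\lambda)\ge\frac14X^{1/2-2\eta}$. Proposition \ref{prop:taub} then gives, for both signs,
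\[\sup_{\lambda/2\le\mu\le2\lambda}\pm R_{\bar g}(\mu)\gtrsim\frac{X^{1/2-2\eta}}{\log X}\gtrsim(\log\lambda)^{1/2-3\eta}.\]
Since $X$ is arbitrarily large and $\eta$ arbitrarily small, the theorem follows. \qed

\end{document}
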